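# An Approximation Dichotomy for Tame Satisfiable CSPs under the Rich 2-to-1 Games Conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** For mildly symmetric ternary CSPs, Bhangale, Khot and Minzer gave a decision algorithm for satisfiable instances and a dictatorship test with matching soundness. They left NP-hardness and search open. We obtain both, the hardness assuming the Rich 2-to-1 Games Conjecture, for a larger class of predicates. The class allows embeddings into $\mathbb Z$, some disconnected relations, and some predicates of every arity. It includes rainbow hypergraph coloring and all ternary CSPs with a primitive automorphism group. If semidefinite programs can be solved exactly, the decision dichotomy needs no symmetry and covers every Boolean CSP of arity three. The main tools are a reduction that can use any dictatorship test with perfect completeness, and a mixed invariance principle for the notion of quasirandomness that this reduction provides.

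## 1 Introduction

### 1.1 Constraint Satisfaction Problems

Fix a finite alphabet $\Sigma$ and a finite collection $\mathcal P$ of predicates on $\Sigma$ of arity at most $k$, at least one of them satisfiable. An instance of Max-$\mathcal P$-CSP is a rational distribution over constraints $P(v_1,\dots,v_{k'})=1$ with $P\in\mathcal P$. Variables may repeat within a constraint. The value of an instance is the largest weight of constraints that one assignment satisfies.

Deciding whether the value is $1$ is always in P or NP-complete [Bul17, Zhu20]. For almost satisfiable instances, Raghavendra [Rag08] matched semidefinite programming with Unique Games hardness. His theorem does not cover satisfiable instances, where linear algebra can do better.

### 1.2 Approximating Satisfiable Instances

The Approximation Dichotomy Conjecture of Bhangale, Khot and Minzer [BKM1, BKM5] predicts a threshold $\alpha_{\mathcal P}$. Telling satisfiable instances from instances of small value should be easy below it and NP-hard above it.

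The closest earlier result is the main theorem of [BKM5]. Call a ternary collection *mildly symmetric* if there are maps $\tau_1,\dots,\tau_\ell:\Sigma\to\Sigma$ that preserve its predicates, such that for every satisfying triple $a$ the set $\{\tau_ia\}\subseteq\Sigma^3$ has no embedding into $\mathbb Z$. Here an *Abelian embedding* of $R\subseteq\prod_j\Sigma_j$ is a tuple of maps $h_j$ from $\Sigma_j$ to an Abelian group, not all constant, with $\sum_jh_j(r_j)=0$ on $R$.

For these collections, [BKM5] give a decision algorithm that combines semidefinite programming with Gaussian elimination, and a matching dictatorship test. They ask for a search algorithm, for a treatment of embeddings into $\mathbb Z$, and for hardness under the following conjecture.

A *rich 2-to-1 game* is a bipartite graph $(U\cup V,E)$ with a 2-to-1 map $\pi_{uv}:[2n]\to[n]$ on each edge. For every $u\in U$, the fibers of a random edge at $u$ must form a uniformly random pairing of $[2n]$. A labeling $\ell$ satisfies $(u,v)$ if $\pi_{uv}(\ell(u))=\ell(v)$.

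**Conjecture 1.1** (Rich 2-to-1 Games Conjecture [BrKM21]). For every $\delta>0$ there is $n$ such that it is NP-hard to distinguish satisfiable rich 2-to-1 games from those of value at most $\delta$.

### 1.3 Our Main Results

Let $R\subseteq\Sigma^s$ be nonempty, with projections $\Sigma_1,\dots,\Sigma_s$. Position $j$ is *connected to* a set $A$ of other positions if the edges $(r_j,r_A)$, $r\in R$, form a connected bipartite graph. Positions $j,j'$ are *linked* if the pairs $(r_j,r_{j'})$ form a bijection from $\Sigma_j$ to $\Sigma_{j'}$. A *reduct* of $R$ keeps one position from each class of linked positions.

**Definition 1.2.** The relation $R$ is *simple* if one of the following holds.

1. For every $j$, the other positions split into two sets, possibly empty, and $j$ is connected to each of them.
2. $R\subseteq\prod_j\Sigma_j$ has no Abelian embedding.

**Definition 1.3.** Let $\Gamma$ be a group of permutations of $\Sigma$ that preserves every $P\in\mathcal P$. The collection $\mathcal P$ is *$\Gamma$-tame* if, for every $P\in\mathcal P$, every nonempty $\Gamma$-invariant subset of $P^{-1}(1)$ has a simple reduct.

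The following examples are verified in Appendix A.

1. **Mildly symmetric collections** are tame for a transitive group, after a restriction of the alphabet that preserves all values. This remains true if the sets $\{\tau_ia\}$ are only assumed to be pairwise connected on $\Sigma$.
2. **Primitive symmetry.** Every collection of arity at most $3$ that is preserved by a primitive group $\Gamma$ is $\Gamma$-tame.
3. **Strong and rainbow coloring.** The predicate "$x_1,\dots,x_k$ are distinct" is $\mathrm{Sym}(\Sigma)$-tame whenever $|\Sigma|\ge k\ge3$. The case $|\Sigma|=k=3$ is singled out as open in [BKM5, BKLM6].
4. **Boolean predicates.** Every Boolean collection of arity at most $3$ is tame for the trivial group.

**Theorem 1.4.** Let $\mathcal P$ be $\Gamma$-tame, with $\Gamma$ transitive. There is $\alpha_{\mathcal P}$ such that the following hold for every $\varepsilon>0$.

1. *Algorithm:* a randomized polynomial-time algorithm finds, on every satisfiable instance, an assignment of expected value at least $\alpha_{\mathcal P}-\varepsilon$. A deterministic one distinguishes satisfiable instances from those of value less than $\alpha_{\mathcal P}-\varepsilon$.
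2. *Test:* there is a dictatorship test using $\mathcal P$ with perfect completeness and soundness $\alpha_{\mathcal P}+\varepsilon$ against resilient functions (Section 3.2).
3. *Hardness:* if Conjecture 1.1 holds and $\alpha_{\mathcal P}+\varepsilon<1$, it is NP-hard to distinguish satisfiable instances from those of value at most $\alpha_{\mathcal P}+\varepsilon$.

Theorem 1.4 holds in the ordinary bit model. The algorithm of [BKM5] is presented with an exact SDP solver, and in that model we can drop transitivity.

**Theorem 1.5.** Let $\mathcal P$ be $\Gamma$-tame for some $\Gamma$; for example, any Boolean collection of arity at most $3$. There is $\beta_{\mathcal P}$ such that:

1. *Algorithm:* a polynomial-time algorithm with an oracle for exact SDP feasibility distinguishes satisfiable instances from those of value less than $\beta_{\mathcal P}$.
2. *Hardness:* if Conjecture 1.1 holds and $\beta_{\mathcal P}<\beta<1$, it is NP-hard to distinguish satisfiable instances from those of value at most $\beta$.

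**Organization.** Section 2 outlines the proof and Section 3 fixes definitions. Section 4 proves the invariance principle, Section 5 gives the reduction, and Section 6 combines them.

### 1.4 Further Remarks and Other Related Work

**What remains open.** We do not cover all pairwise connected predicates of arity $4$ or more. These include relations such as 4-term progressions, for which product functions are not the only source of correlation (see [Min26]). We do not remove the oracle from Theorem 1.5, and our constants are not effective.

Proofs of the Unique Games Conjecture and of the 2-to-1 Conjecture with perfect completeness have been announced [OAI26]; see also [FMW26]. Our reduction needs richness, and to our knowledge Conjecture 1.1 is still open.

**Related work.** Braverman, Khot, Lifshitz and Minzer [BrKLM21] derive hardness from Conjecture 1.1 for connected tests, which have no Abelian embeddings. Our use of the long code and of slices follows [BrKM21, BrKLM21]. Influences under random pairings are also studied in [BM26]. Bhangale and Zhang [BZ26] prove optimal hardness for generalized linear equations.

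The hybrid algorithm, the mixed space, and the decoupling of product functions from low-degree functions come from [BKM5]. They are developed further in [BKLM26], again without embeddings into $\mathbb Z$. We rely on the inverse theorems of [BKLM6, BKLM7]. Condition 1 of Definition 1.2 is modeled on Cauchy–Schwarz complexity [GT10]. Singleton pruning appears in [CZ23], and minimax arguments for rounding appear in [KTW14, BR15].

## 2 Techniques

**Resilience.** Evaluate $f$ at several correlated points and multiply the results. We call $f$ resilient if the expectation of every such product is nearly unaffected by conditioning on one coordinate of all the points. The definition mentions no decomposition of $f$, which makes it usable in a reduction.

**The reduction.** A standard long code test sees an average of many tables. A product of averages may have an influential coordinate that no single table reveals. We therefore follow each query by a long random walk that preserves its value in the satisfiable case. The averaged tables then agree almost perfectly across edges. Products of their values agree as well, and can be decoded.

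**The invariance principle.** In an ultralimit, the part of $f$ that a test sees is a sum $\sum_c\chi_cg_c$, with product functions $\chi_c$ and noise-stable functions $g_c$. Resilience forces each single coordinate to act on this sum by multiplying its terms by phases. The phases can be absorbed into the $\chi_c$, which leaves the $g_c$ with small influences. Random solutions of a linear system then simulate the $\chi_c$, and Gaussians simulate the $g_c$.

## 3 Preliminaries

### 3.1 Inverse Theorems and the Invariance Principle

We use the Efron–Stein decomposition, and write $g^{\le d}$ and $g^{>d}$ for the low-degree and high-degree parts of $g$. The influence of coordinate $i$ is $\|g-\mathbb E_ig\|_2^2$. The operator $\mathrm N_\delta$ resamples each coordinate independently with probability $\delta$. A *product function* is $\chi(x)=\prod_i\chi_i(x_i)$ with $|\chi_i|=1$.

**Theorem 3.1.** Let $\mu$ be a distribution on a product of $s$ finite sets, and let $\varepsilon>0$. There are $d$ and $\delta>0$ such that the following hold for large $n$ and all 1-bounded $f_1,\dots,f_s$ with $|\mathbb E_{\mu^n}\prod_jf_j(x_j)|\ge\varepsilon$.

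1. [BKLM6, Theorem 1] Suppose $s=3$ and the support of $\mu$ is pairwise connected. Then $|\langle f_1,L\chi\rangle|\ge\delta$ for a product function $\chi$ and some $L$ of degree at most $d$ with $\|L\|_2\le1$.
2. [BKLM7, Theorem 1] Suppose the support of $\mu$ has no Abelian embedding. Then $\langle f_1,\mathrm N_\delta f_1\rangle\ge\delta$.

**Corollary 3.2.** Suppose the support of $\mu$ is simple. Under the correlation hypothesis of Theorem 3.1, for each $j$ there is a product function $\chi$ with $\langle f_j\bar\chi,\mathrm N_\delta(f_j\bar\chi)\rangle\ge\delta$, where $\delta=\delta(\mu,\varepsilon)>0$.

*Proof.* Only condition 1 of Definition 1.2 needs an argument. Group the positions as $(x,y,z)=(x_j,x_A,x_B)$, so that the correlation is $\mathbb E f_j(x)g(y)h(z)$. By Cauchy–Schwarz,
$$\varepsilon^2\le \mathbb E\, f_j(x)\overline{f_j(x')}\,g(y)\overline{g(y')},$$
where $(x,y)$ and $(x',y')$ are independent given $z$.

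The triple $(x,x',(y,y'))$ is pairwise connected. The graph between $x$ and $x'$ contains the diagonal and joins any two symbols that share a $z$. The graph between $x$ and $(y,y')$ contains every edge $(x,(y,y))$ with $(x,y)$ in the support, and the same holds for $x'$. Theorem 3.1(1) now gives $f_j\bar\chi$ constant weight on degrees at most $d$. ∎

**Theorem 3.3** ([MOO10], in the multidimensional form of [IM12]). Fix a finite probability space, a mean-zero random vector $\varphi$ on it, and $d,N\in\mathbb N$. Let $\xi$ be the centered Gaussian vector with the same covariance. Let $L=(L_1,\dots,L_N)$ be polynomials in independent copies of $\varphi$, each monomial using each copy at most once. Suppose they have degree at most $d$, norm at most $1$, and all influences at most $\tau$. Then every 1-Lipschitz $\Psi$ satisfies
$$|\mathbb E\Psi(L(\varphi))-\mathbb E\Psi(L(\xi))|=o_{\tau\to0}(1),$$
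uniformly in $L$ and $\Psi$.

### 3.2 Tests, Rounding Schemes and Resilience

**Patterns.** Linked variables will be rounded together, and patterns record how. Let $Y$ be the set of maps $\mathrm{Sym}(\Sigma)\to\Sigma$, and let $\Delta(Y)$ be the set of distributions on $Y$.

A *pattern* $\Pi$ consists of a predicate $P\in\mathcal P$ of arity $k'$, a surjection $\iota:[k']\to[s]$, and permutations $\sigma_1,\dots,\sigma_{k'}$ of $\Sigma$. A tuple $r\in\Sigma^s$ *satisfies* $\Pi$ if $P(\sigma_1r_{\iota(1)},\dots,\sigma_{k'}r_{\iota(k')})=1$. The payoff of $\Pi$ is
$$Q(y_1,\dots,y_s)=P\big(y_{\iota(1)}(\sigma_1),\dots,y_{\iota(k')}(\sigma_{k'})\big),$$
extended multilinearly to $\Delta(Y)^s$. On a first reading one may take $\iota$ and the $\sigma_l$ to be identities, and $Y=\Sigma$.

**Views and tests.** Call a distribution *algebraic* if its probabilities are algebraic numbers. Fix a finite set $\mathfrak M$ of algebraic distributions on $\Sigma$.

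A *frame* is a simple relation $R\subseteq\Sigma^s$, $s\le k$, together with $p_1,\dots,p_s\in\mathfrak M$ that are the marginals of some distribution with support exactly $R$. In particular, each $p\in\mathfrak M$ gives a unary frame.

A *view* $T$ consists of a pattern, a frame all of whose tuples satisfy the pattern, and a distribution $\mu$ supported within $R$ with marginals $p_1,\dots,p_s$. It is a *test* if $\mu$ is algebraic and its support is all of $R$. The views form a finite disjoint union of polytopes, and the tests are a countable dense subset. For $f:\Sigma^n\to\Delta(Y)$, put
$$\mathrm{Val}(f,T)=\mathbb E_{(x_1,\dots,x_s)\sim\mu^n}\,Q(f(x_1),\dots,f(x_s)).$$

Given $g:\Sigma^n\to\Sigma$, let $\hat g(x)\in Y$ be the map $\sigma\mapsto g(\sigma x)$. Then $\mathrm{Val}(\hat g,T)$ is the acceptance probability of the check $P((g(\sigma_lx_{\iota(l)}))_l)=1$. Dictators always pass this check.

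**Rounding schemes.** For $p\in\mathfrak M$, let $\varphi_p$ be a vector of real functions that together with $1$ form an orthonormal basis of $L^2(p)$. Write $\mathbf 1_a$ for the unit vector at $a$, and put
$$\mathrm{Aff}_M(R)=\Big\{\sum_{r\in R}\lambda_r(\mathbf 1_{r_1},\dots,\mathbf 1_{r_s}):\lambda\in\mathbb Z_M^R,\ \sum_r\lambda_r=1\Big\}.$$

A *rounding scheme* $F$ consists of integers $n,M$ and, for each $p\in\mathfrak M$, a map
$$F_p:(\mathbb Z_M^\Sigma)^n\times(\mathbb R^{|\mathrm{supp}\,p|-1})^n\to\Delta(Y)$$
that is continuous in its second argument. For a view $T$, define
$$\mathrm{Round}(F,T)=\mathbb E\,Q\big(F_{p_1}(z_1,\xi_1),\dots,F_{p_s}(z_s,\xi_s)\big).$$
Here $(z_1,\dots,z_s)$ consists of $n$ independent uniform samples from $\mathrm{Aff}_M(R)$. Independently, $(\xi_1,\dots,\xi_s)$ consists of $n$ independent centered Gaussian vectors with the covariance of $(\varphi_{p_j}(r_j))_j$, $r\sim\mu$. The quantity $\mathrm{Round}(F,T)$ is continuous in this covariance.

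**Resilience.** A *statistic* is a pair $(\nu,b)$, where $\nu$ is an algebraic distribution on some $\Sigma^m$ with all marginals in $\mathfrak M$, and $b\in Y^m$. Sample $(x_1,\dots,x_m)\sim\nu^n$, let $h_i\in\Sigma^m$ be the $i$th column, and put $G=\prod_lf(x_l)_{b_l}$. The *deviation* of $f$ on the statistic is
$$\max_{i\in[n],\ \omega\in\mathrm{supp}\,\nu}\big|\mathbb E[G\mid h_i=\omega]-\mathbb EG\big|.$$

Enumerate the statistics. We call $f$ *$t$-resilient* if $n\ge t$ and its deviation on each of the first $t$ statistics is at most $1/t$. A $\Sigma$-valued $g$ is called $t$-resilient if $\hat g$ is.

Let $W_t\subseteq[0,1]^{\text{tests}}$ be the closure of the set of vectors $\mathrm{Val}(f,\cdot)$ with $f$ $t$-resilient. Put $W=\bigcap_tW_t$. This set is compact, and it is nonempty because constant functions are resilient. For a finitely supported distribution $\mathcal D$ on tests, define
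$$\mathrm{sound}(\mathcal D)=\max_{w\in W}\mathbb E_{T\sim\mathcal D}\,w(T).$$
By compactness, for every $\varepsilon>0$ there is $t$ such that
$$\mathbb E_{T\sim\mathcal D}\mathrm{Val}(f,T)\le\mathrm{sound}(\mathcal D)+\varepsilon\quad\text{for every $t$-resilient }f.\tag{1}$$

## 4 The Mixed Invariance Principle

**Theorem 4.1.** For every $w\in W$ and $\varepsilon>0$ there is a rounding scheme $F$ such that $|w(T)-\mathrm{Round}(F,T)|\le\varepsilon$ for every test $T$.

Choose $t$-resilient functions $f_t$ on $\Sigma^{n_t}$ with $\mathrm{Val}(f_t,T)\to w(T)$ for all $T$. Limits in $t$ are taken along a fixed nonprincipal ultrafilter, and we usually omit $t$.

### 4.1 Limit Functions

Let $(\Omega,\nu)$ be a finite probability space. A *limit function* is a uniformly bounded sequence $g_t:\Omega^{n_t}\to\mathbb C$, taken modulo sequences with $\lim\|g_t\|_2=0$. Limit functions are the bounded measurable functions on a probability space, the Loeb space (see [ES12]). In particular, conditional expectations are available. A *coordinate* $i$ is a sequence $i_t\in[n_t]$.

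There is one such space for each $p\in\mathfrak M$, and $(f_t)$ defines a $\Delta(Y)$-valued limit function $f$ on each. We call $p$ the *sort* of a function. All constructions below are made for every sort. In an expression $g(x_j)$, the sort is the marginal of $x_j$.

A limit function $g$ is *stable* if $\|g-\mathrm N_\delta g\|_2\to0$ as $\delta\to0$. Equivalently, $\|g^{>d}\|_2\to0$ as $d\to\infty$. Stable functions are closed under sums, products, conjugation and bounded $L^2$ limits. Hence they are exactly the bounded functions measurable in some $\sigma$-algebra $\mathcal S$.

**Fact 4.2.** A product function $\chi$ is stable if $\lim\sum_i\mathrm{Var}(\chi_i)<\infty$. Otherwise it is orthogonal to every stable function. Which case holds depends only on the support of $\nu$.

*Proof.* We have $\langle\chi,\mathrm N_\delta\chi\rangle=\prod_i(1-\delta\,\mathrm{Var}\,\chi_i)$ and $\|\mathrm N_\delta\chi\|_2^2=\prod_i(1-(2\delta-\delta^2)\mathrm{Var}\,\chi_i)$. Variances under two measures with the same support are comparable. ∎

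A *class* is an element of the group of product functions modulo the stable ones. Let $\mathcal K$ be the $\sigma$-algebra generated by $\mathcal S$ and all product functions. By Fact 4.2, $L^2(\mathcal K)$ is the orthogonal sum of the spaces $\chi_cL^2(\mathcal S)$, where $\chi_c$ represents the class $c$. The component of $g$ in this space is
$$g^{(c)}=\chi_c\,\mathbb E[g\bar\chi_c\mid\mathcal S].$$
The *spectrum* of $g$ is the countable set of classes $c$ with $g^{(c)}\ne0$.

### 4.2 The Regularity Lemma

Call a family of limit functions *resilient* if
$$\mathbb E\Big[\prod_lg_l(x_l)\ \Big|\ h_i=\omega\Big]=\mathbb E\prod_lg_l(x_l)\tag{2}$$
for all members $g_1,\dots,g_m$, every algebraic $\nu$ with the appropriate marginals, every coordinate $i$ and every $\omega\in\mathrm{supp}\,\nu$. The components of $f$ form a resilient family.

**Lemma 4.3.** There is a $\mathcal K$-measurable $\Delta(Y)$-valued function $f'$ whose components form a resilient family, and such that $\mathrm{Val}(f',T)=w(T)$ for every test $T$.

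*Proof.* A *dual* of $g_1,\dots,g_m$, $m\ge0$, is a function
$$x_0\mapsto\mathbb E\Big[\prod_{l=1}^mg_l(x_l)\ \Big|\ x_0\Big],$$
where $(x_0,\dots,x_m)\sim\nu^n$ and $\nu$ is algebraic with marginals in $\mathfrak M$. Let $\mathfrak D$ be the linear span of the duals of components of $f$. It contains the constants and the components of $f$.

Two distributions with a common marginal can be glued along it, with the two sides conditionally independent. Gluing shows that $\mathfrak D$ is closed under products and duals. It also shows that $\mathfrak D$ is resilient. Indeed, for duals of components of $f$, each side of (2) expands into an expectation involving $f$ under a glued distribution. Conditioning on the original column is an average of conditionings on the glued column.

Let $\mathcal A$ be the $\sigma$-algebra generated by $\mathfrak D$. The algebra $\mathfrak D$ is closed under conjugation, so it is dense in $L^m(\mathcal A)$ for every finite $m$. Conditioning on a column multiplies densities by a bounded factor. Hence the bounded $\mathcal A$-measurable functions are also resilient and closed under duals.

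Now let $\mu$ be the distribution of a test, and let $D(x_j)=\mathbb E[\prod_{l\ne j}g_l(x_l)\mid x_j]$ with each $g_l$ bounded. We claim that $D$ is $\mathcal K$-measurable. Put $g=\bar D-\mathbb E[\bar D\mid\mathcal K]$. Then
$$\|g\|_2^2=\mathbb E\,g(x_j)\prod_{l\ne j}g_l(x_l).$$
If this is positive, Corollary 3.2 shows that $g$ correlates with $\chi\,\mathrm N_\delta(g\bar\chi)$ for some $\chi$ and $\delta>0$. That function is $\mathcal K$-measurable, which contradicts $\mathbb E[g\mid\mathcal K]=0$.

Put $f'=\mathbb E[f\mid\mathcal A\cap\mathcal K]$. In $\mathrm{Val}(f,T)$, replace $f$ by $f'$ one position at a time. At each step the dual of the other positions is $\mathcal A\cap\mathcal K$-measurable, so the value does not change. ∎

From now on $f$ denotes $f'$.

### 4.3 Single Coordinates Act by Rotations

For each sort, let $\Lambda$ be the countable group of classes generated by the spectrum of $f$. For $u$ in the compact dual group $\widehat\Lambda$, and $g$ with spectrum in $\Lambda$, define
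$$\rho_ug=\sum_cu(c)g^{(c)}.$$
The operator $\rho_u$ is unitary, and $u\mapsto\rho_ug$ is continuous.

For a frame $R$, let $\Lambda_R$ be the group of tuples $(c_1,\dots,c_s)$ for which $\prod_j\chi_{c_j}(x_j)$ is stable on $R^n$. Here $c_j$ lies in the group $\Lambda$ of sort $p_j$. Let $H_R$ be the annihilator of $\Lambda_R$ in the product of the dual groups.

Write $g^{i\to a}$ for $g$ with coordinate $i$ set to $a$. This operation preserves each space $\chi_cL^2(\mathcal S)$. Fix a symbol $a_0$ in the support of each sort.

**Lemma 4.4.** For every coordinate $i$, every sort and every symbol $a$ in its support, there is $u_i(a)\in\widehat\Lambda$ with
$$f^{i\to a}=\rho_{u_i(a)}f^{i\to a_0}.$$
Moreover, $(u_i(r'_j)/u_i(r_j))_j\in H_R$ for every frame $R$ and all $r,r'\in R$.

*Proof.* Fix a frame and an algebraic $\mu$ with support $R$ and the given marginals. For rational $\delta>0$, put each coordinate in a set $B$ with probability $\delta$, and sample $y,y'\sim\mu^B$ independently. For bounded functions $g_j,g'_j$ with spectra in $\Lambda$, consider the random variable
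$$Z_\delta(g,g')=\sum_j\big\|g_j^{B\to y_j}-{g'_j}^{B\to y'_j}\big\|_2^2.$$
The norms are over the coordinates outside $B$. By the law of $Z_\delta$ we mean the limit in $t$ of its laws.

*Claim.* As $\delta\to0$, $Z_\delta(g,g')$ converges in law to $\sum_j\|\rho_{u_j}g_j-g'_j\|_2^2$, where $u$ is Haar distributed on $H_R$.

The square roots of both random variables depend continuously on $g,g'\in L^2$, uniformly in $\delta$. So we may assume that $g_j=\sum_c\chi_cg_{j,c}$ and $g'_j=\sum_c\chi_cg'_{j,c}$ are finite sums with stable coefficients.

By stability, leaving the coefficients unrestricted on $B$ changes $Z_\delta$ by an amount that tends to $0$ in probability as $\delta\to0$. Let $c\ne c'$. The second formula in the proof of Fact 4.2, averaged over $B$, shows that the part of $\chi_c\bar\chi_{c'}$ outside $B$ is asymptotically orthogonal to every fixed stable function. The cross terms therefore vanish, and
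$$Z_\delta(g,g')\approx\sum_{j,c}\|U_{j,c}\,g_{j,c}-g'_{j,c}\|_2^2,\qquad U_{j,c}=\prod_{l\in B}\chi_{c,l}(y_{j,l})\overline{\chi_{c,l}(y'_{j,l})}.$$

For integers $m_{j,c}$, let $\Xi=\prod_{j,c}\chi_c(x_j)^{m_{j,c}}$, a product function on $R^n$. Then
$$\mathbb E\prod_{j,c}U_{j,c}^{m_{j,c}}=\prod_l\big(1-\delta\,\mathrm{Var}_\mu\,\Xi_l\big).$$
In the limit this is $1-O(\delta)$ if $\Xi$ is stable, and $0$ otherwise. As $\delta\to0$ these become the moments of $(u_j(c))_{j,c}$, which proves the claim.

Each moment of $Z_\delta(f,f)$ is a linear combination of expectations of the form (2). To see this, use an independent sample outside $B$ for each factor. By resilience, the law of $Z_\delta(f,f)$ is unchanged if we condition on $i\in B$, $y_i=r$ and $y'_i=r'$. Under this conditioning it is the law of $Z_\delta(g,g')$ with $g_j=f^{i\to r_j}$ and $g'_j=f^{i\to r'_j}$. By the claim, the two variables
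$$\sum_j\|\rho_{u_j}f-f\|_2^2\qquad\text{and}\qquad\sum_j\|\rho_{u_j}f^{i\to r_j}-f^{i\to r'_j}\|_2^2$$
have the same law. The first law has $0$ in its support. By compactness, there is $u\in H_R$ with
$$f^{i\to r'_j}=\rho_{u_j}f^{i\to r_j}\quad\text{for all }j.\tag{3}$$

For unary frames, (3) gives the elements $u_i(a)$. It follows that all the functions $f^{i\to a}$ have the same spectrum, which is then the spectrum of $f$. This spectrum generates $\Lambda$, so $u_j$ in (3) is unique and equals $u_i(r'_j)/u_i(r_j)$. ∎

### 4.4 Constructing the Rounding Scheme

Write $\mathbb T=\mathbb R/\mathbb Z$ and $e(\theta)=e^{2\pi\mathbf i\theta}$. For each sort choose a finite set $S\subseteq\Lambda$ with $\|f-\sum_{c\in S}f^{(c)}\|_2\le\varepsilon$. We describe representatives of these classes by maps $\theta_i:\mathrm{supp}\,p\to\mathbb T^S$, $i\in[n]$, through
$$\vartheta(x)=\sum_i\theta_i(x_i),\qquad\chi_c(x)=e(\vartheta(x)_c).$$
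Taking all sorts together, each $\theta_i$ is a point of one fixed torus.

For a frame $R$ and $m=(m_1,\dots,m_s)$ with $m_j\in\mathbb Z^S$, put
$$\psi_{m,\theta}(r)=\sum_j\langle m_j,\theta(r_j)\rangle.$$
Call $m$ a *relation* if the product function $\prod_ie(\psi_{m,\theta_i})$ is stable on $R^n$. This says that the corresponding tuple of classes lies in $\Lambda_R$, so it does not depend on the representatives. Let $\mathcal G$ be the closed subgroup of all $\theta$ for which $\psi_{m,\theta}$ is constant on $R$, for every frame and every relation $m$. We adjust the representatives in three steps.

**Step 1: making the relations exact.** There are finitely many frames, and the relations of each form a finitely generated group. So $\mathcal G$ is the kernel of a homomorphism between tori, given by the differences $\psi_{m,\theta}(r)-\psi_{m,\theta}(r')$ for the generators $m$. By linear algebra near the kernel, and compactness elsewhere,
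$$\mathrm{dist}(\theta,\mathcal G)^2\le C\sum_{\text{generators }m}\mathrm{Var}\,e(\psi_{m,\theta}).$$
By Fact 4.2, $\sum_i\mathrm{dist}(\theta_i,\mathcal G)^2$ is bounded. Move each $\theta_i$ to a nearest point of $\mathcal G$. This multiplies each $\chi_c$ by a stable product function, so it preserves the classes.

Write $f^{(c)}=\chi_cg_c$ with $g_c$ stable. Choose $d$ so that $\sum_{c\in S}\|g_c^{>d}\|_2\le\varepsilon$ for every sort.

**Step 2: removing influences.** Fix $\tau>0$. Let $J$ be the set of coordinates with influence above $\tau$ on some $g_c$, of any sort. By stability, $J$ has bounded size. For $i\in J$, redefine $\theta_i$ by
$$e(\theta_i(a)_c)=u_i(a)(c).$$
The second assertion of Lemma 4.4 says that the new $\theta_i$ lies in $\mathcal G$. The first says that the new $g_c=f^{(c)}\bar\chi_c$ does not depend on coordinate $i$.

The new $g_c$ is the old one times a unimodular function of $x_J$. So the influences outside $J$ are unchanged, and all influences are now at most $\tau$ in the limit. Also, for every setting of $x_J$, the new $g_c$ is a unimodular constant times the corresponding restriction of the old one. Averaging over settings shows that $\|g_c^{>d}\|_2$ has not increased.

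**Step 3: choosing a modulus.** Torsion points are dense in $\mathcal G$. Move each $\theta_i$ by at most $1/(tn_t)$ to such a point. The limit functions do not change. For each $t$ there is now an integer $M$ with $M\theta_i=0$ for all $i$, and $\vartheta$ extends to $z\in(\mathbb Z_M^\Sigma)^n$ by
$$\vartheta(z)=\sum_i\sum_{a\in\mathrm{supp}\,p}z^{(i)}(a)\,\theta_i(a).$$

Let $L_c$ be $g_c^{\le d}$, written as a polynomial in the variables $\varphi_p(x_i)$. Let $\mathrm{Proj}:\mathbb C^Y\to\Delta(Y)$ be the nearest-point map, which is 1-Lipschitz. We define the scheme
$$F^{\tau,t}(z,\xi)=\mathrm{Proj}\Big(\sum_{c\in S}e(\vartheta(z)_c)\,L_c(\xi)\Big).$$

### 4.5 Moving to the Mixed Space

*Proof of Theorem 4.1.* Fix a test $T$. Constants in $O(\varepsilon)$ depend only on $\Sigma$ and $k$. Since $\mathrm{Proj}$ fixes $\Delta(Y)$,
$$w(T)=\mathbb E\,Q\Big(\Big(\mathrm{Proj}\sum_ce(\vartheta(x_j)_c)\,g_c(x_j)\Big)_j\Big)+O(\varepsilon).\tag{4}$$

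Let $\Theta=(\vartheta(x_j))_j$. If $m$ is a relation, then $e(\langle m,\Theta\rangle)$ is the constant $\prod_ie(\psi_{m,\theta_i})$, because $\theta_i\in\mathcal G$. Otherwise it is orthogonal to all stable functions on $R^n$. Hence, in the limit, $\Theta$ is independent of the stable functions $g_c(x_j)$.

The tuple $(\vartheta(z_j))_j$ has the same limiting law as $\Theta$. To check this, represent the $i$th sample from $\mathrm{Aff}_M(R)$ by a uniform $\lambda^{(i)}\in\mathbb Z_M^R$ with sum $1$. The character $m$ evaluates to
$$\prod_ie\Big(\sum_r\lambda^{(i)}_r\psi_{m,\theta_i}(r)\Big).$$
For a relation, this is the same constant as above. Otherwise some $\psi_{m,\theta_i}$ is nonconstant, and the expectation is $0$.

We now make four replacements in (4).

1. Replace $\Theta$ by an independent copy. In the limit this costs nothing.
2. Replace $g_c$ by $L_c$, at a cost of $O(\varepsilon)$.
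3. For each fixed value of $\Theta$, replace the inputs of the $L_c$ by Gaussians. By Theorem 3.3 this costs $o_{\tau\to0}(1)$.
4. Replace $\Theta$ by $(\vartheta(z_j))_j$. The expectation over the Gaussians is Lipschitz in $\Theta$, uniformly in $t$, so in the limit this costs nothing.

Thus, for each test $T$,
$$\big|w(T)-\lim_t\mathrm{Round}(F^{\tau,t},T)\big|\le O(\varepsilon)+o_{\tau\to0}(1).\tag{5}$$

It remains to find one scheme that works for all tests. We claim that the functions $\mathrm{Round}(F^{\tau,t},\cdot)$ are equicontinuous on the space of views. For two nearby views, couple their Gaussians $\xi,\xi'$ through the square roots of the covariance matrices. For each position $j$, the cross-covariance $A$ of one copy of $\xi_j$ and $\xi'_j$ satisfies $\|A\|\le1$ and $\|I-A\|\le\eta$, where $\eta$ tends to $0$ with the distance between the views. Since $\|I-A^{\otimes l}\|\le l\eta$, we get
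$$\mathbb E|L_c(\xi_j)-L_c(\xi'_j)|^2\le2d\eta\,\|L_c\|_2^2.$$
Neither $d$ nor $S$ depends on $\tau$ or $t$, so the claim follows.

By the Arzelà–Ascoli theorem, the limit in $t$ in (5) is uniform. A subsequence of these limits converges uniformly as $\tau\to0$. By (5), the resulting function is within $O(\varepsilon)$ of $w$ on every test. Some $\mathrm{Round}(F^{\tau,t},\cdot)$ is uniformly within $\varepsilon$ of that function. Rescaling $\varepsilon$ finishes the proof. ∎

## 5 From Dictatorship Tests to Hardness

**Theorem 5.1.** Assume Conjecture 1.1. Let $\mathcal D$ be a finitely supported distribution on tests, and let $\varepsilon>0$ satisfy $\mathrm{sound}(\mathcal D)+\varepsilon<1$. Then it is NP-hard to distinguish satisfiable instances of Max-$\mathcal P$-CSP from those of value at most $\mathrm{sound}(\mathcal D)+\varepsilon$.

The proof never uses that frames are simple. It applies to any finite collection of predicates.

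### 5.1 Random Pairings

**Lemma 5.2.** Fix a finite set $\Omega$ and $c>0$. Let $m_\omega\ge cm$, $\omega\in\Omega$, be integers with sum $m$. Let $\pi$ be a uniform pairing of $2m$ points. Form $y\in\Omega^{2m}$ by distributing the symbols uniformly among the pairs, with $m_\omega$ pairs receiving $\omega$. Then the maximal correlation of $\pi$ and $y$ is $o(1)$ as $m\to\infty$.

*Proof.* First let $\Omega=\{0,1\}$. The operator $G\mapsto\mathbb E[\mathbb E[G\mid\pi]\mid y]$ commutes with permutations of the points. The space of functions on a slice is multiplicity-free, and its $d$th irreducible component contains
$$G_d(y)=\prod_{i\le d}(y_{a_i}-y_{b_i}),$$
where the $a_i,b_i$ are distinct points (see [Fil16]). It suffices to bound the eigenvalue $\lambda_d$ of $G_d$ for $d\ge1$.

Fix $y$ with $y_{a_i}=1$ and $y_{b_i}=0$ for all $i$. Sample $\pi$ given $y$, and then $y'$ given $\pi$. Then $\lambda_d=\mathbb EG_d(y')$.

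With probability $1-O(d/m)$, neither $a_1$ nor $b_1$ is paired with another of the $2d$ points. In that case, exchanging the symbols on their two pairs negates $G_d(y')$. So $|\lambda_d|=O(d/m)$.

If $d\ge\sqrt m$, greedily choose $\lfloor\sqrt m/3\rfloor$ indices $i$ whose points $a_i,b_i$ all lie in different pairs of $\pi$. For each in turn, the conditional probability that $y'_{a_i}\ne y'_{b_i}$ is at most $2/3$. So $\lambda_d=o(1)$ in this range too.

For general $\Omega$, reveal the positions of one symbol at a time, and write $G-\mathbb EG$ as a sum of $|\Omega|-1$ martingale differences. Given the earlier positions, the pairing of the remaining points is uniform, and the Boolean case applies to the next difference. ∎

Let $\nu$ have full support on $\Omega$. Given a pairing $\pi$ of $[2n]$, form $y$ by giving the pairs independent symbols from $\nu$. For $G:\Omega^{2n}\to[0,1]$, a symbol $\omega$ and a pair $e\in\pi$, put
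$$\psi(\pi,e)=\mathbb E[G(y)\mid\pi,\ y_e=\omega]-\mathbb E[G(y)\mid\pi].$$

**Lemma 5.3.** For all $\nu,\omega$ and $\tau>0$ there is $K$ such that the following holds for large $n$. Every $G$ has a list $\mathcal L\subseteq[2n]$ of size at most $K$ such that, with probability $1-o(1)$ over $\pi$, every $e\in\pi$ with $|\psi(\pi,e)|\ge\tau$ meets $\mathcal L$. The $o(1)$ term is uniform in $G$.

*Proof.* Put $\zeta=\mathbf 1_\omega/\nu(\omega)-1$, so that $\psi(\pi,e)=\mathbb E[G(y)\zeta(y_e)\mid\pi]$.

The numbers of pairs receiving each symbol are independent of $\pi$, and all are linear in $n$ with probability $1-o(1)$. So Lemma 5.2 gives
$$\mathrm{Var}_\pi\,\mathbb E[G\mid\pi]=o(1)\tag{6}$$
uniformly over $[0,1]$-valued $G$, for pairings of any growing set of points.

*Re-pairing changes little.* Choose $\lfloor(n-1)/2\rfloor$ or $\lceil(n-1)/2\rceil$ random pairs of $\pi$, and pair their points afresh to obtain $\pi'$. Let $H_\pi$ be the expectation of $G$ given $\pi$ and the symbols on the kept pairs, and define $H_{\pi'}$ likewise. Applying (6) for each setting of these symbols gives $\mathbb E\|H_\pi-H_{\pi'}\|_2^2=o(1)$. The functions $\zeta(y_e)$ for kept pairs $e$ are orthogonal. By Bessel's inequality,
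$$\mathbb E\sum_{e\text{ kept}}\big(\psi(\pi,e)-\psi(\pi',e)\big)^2=o(1).\tag{7}$$

*Concentration.* Fix $e$, and regard $\phi=\psi(\cdot,e)$ as a function of the pairing of the other points. Let $X$ be the union of $\lfloor(n-1)/2\rfloor$ random pairs of that pairing. Lemma 5.2 gives $\mathrm{Var}\,\mathbb E[\phi\mid X]\le\frac12\mathrm{Var}\,\phi$, and so
$$\mathrm{Var}\,\phi\le2\,\mathbb E\,\mathrm{Var}(\phi\mid X).$$
Given $X$, the pairings inside and outside $X$ are independent. By the Efron–Stein inequality, the right side is at most the sum of the mean squared changes caused by re-pairing each side. By (7), this sum is $o(1/n)$ on average over $e$. With $\bar\psi(e)=\mathbb E[\psi(\pi,e)\mid e\in\pi]$, we conclude that
$$\mathbb E\sum_{e\in\pi}\big(\psi(\pi,e)-\bar\psi(e)\big)^2=o(1).\tag{8}$$

*The list.* Given $y$, the pairing $\pi$ is uniform among those compatible with $y$. So for $e=\{a,b\}$,
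$$\Pr[e\in\pi\mid y]=\frac{\mathbf 1[y_a=y_b]}{N-1},$$
where $N$ is the number of occurrences of $y_a$ in $y$. Bayes' rule and the law of large numbers give
$$\bar\psi(e)=\mathbb E[G(y)Z_e(y)]+o(1),\qquad Z_e(y)=\frac{\zeta(y_a)\mathbf 1[y_a=y_b]}{\nu(y_a)}.$$

Any fixed number of coordinates of $y$ are asymptotically independent with law $\nu$. So for $l$ disjoint pairs, the variables $Z_e$ are asymptotically independent, with mean $0$ and variance $C=\sum_{\omega'\in\Omega}\zeta(\omega')^2$. If all these pairs have $|\bar\psi(e)|\ge\tau/2$, then summing with signs gives $l\tau/2\le\sqrt{Cl}+o(1)$. Thus $l$ is bounded.

Let $\mathcal L$ be the set of points of a maximal matching among the pairs with $|\bar\psi(e)|\ge\tau/2$. A pair that avoids $\mathcal L$ and has $|\psi(\pi,e)|\ge\tau$ contributes at least $\tau^2/4$ to the sum in (8). Markov's inequality finishes the proof. ∎

### 5.2 The Reduction

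*Proof of Theorem 5.1.* Choose $t$ so that (1) holds with $\varepsilon/3$. We then choose a large integer $\kappa$, and finally a small soundness $\delta$ in Conjecture 1.1. Every game has value at least $1/n$, so $n$ is large when $\delta$ is small.

The variables of the instance are the pairs $(v,x)\in V\times\Sigma^n$. One step of a random walk from $(v,x)$ is as follows.

1. Choose a random edge $(u,v)$ at $v$, and put $y=x\circ\pi_{uv}\in\Sigma^{2n}$.
2. Choose uniformly an edge $(u,v')$ at $u$ such that $y$ is constant on the fibers of $\pi_{uv'}$.
3. Move to $(v',x')$, where $x'\circ\pi_{uv'}=y$.

To sample a constraint, choose the endpoint $v\in V$ of a random edge, a test $T\sim\mathcal D$, and $(x_1,\dots,x_s)\sim\mu^n$. For each $j\in[s]$ and $\sigma\in\mathrm{Sym}(\Sigma)$, run an independent $\kappa$-step walk from $(v,\sigma x_j)$, ending at $X_{j,\sigma}$. Output the constraint
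$$P\big(X_{\iota(1),\sigma_1},\dots,X_{\iota(k'),\sigma_{k'}}\big)=1.$$
The instance has polynomial size. There are constantly many outcomes $(T,x_1,\dots,x_s)$. We replace their distribution by a rational one with the same support, changing all values by at most $\varepsilon/3$.

**Completeness.** Given a satisfying labeling $\ell$, assign $x_{\ell(v)}$ to $(v,x)$. The walk preserves this value, and every tuple of $R$ satisfies the pattern. So all constraints hold.

**Soundness.** Encode an assignment as a function $a$ whose values are unit vectors in $\mathbb R^\Sigma$. Let $A$ be the transition operator of the walk. Put $g=A^\kappa a$, and define the $\Delta(Y)$-valued function
$$f_v(x)=\bigotimes_\sigma g(v,\sigma x).$$
Before the weights are made rational, the value of the assignment is $\mathbb E_v\mathbb E_{T\sim\mathcal D}\mathrm{Val}(f_v,T)$. It suffices to show that $f_v$ fails to be $t$-resilient with probability at most $\varepsilon/3$.

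Let $g'(u,y)$ be the average of $g(v,x)$ over the edges $(u,v)$ and points $x$ with $x\circ\pi_{uv}=y$. Define it arbitrarily in $\Delta(\Sigma)$ if there are none. Fix any distribution $p$ on $\Sigma$, and sample a uniform edge and $x\sim p^n$. Given $(u,y)$, all compatible edges are equally likely. So $A$ is a conditional expectation followed by its adjoint, and its spectrum lies in $[0,1]$. Therefore
$$\mathbb E\|g(v,x)-g'(u,x\circ\pi_{uv})\|_2^2=\langle g,(I-A)g\rangle\le\max_{0\le\lambda\le1}\lambda^{2\kappa}(1-\lambda)\le\frac1{2\kappa}.\tag{9}$$

Put $f'_u(y)=\bigotimes_\sigma g'(u,\sigma y)$. For each of the first $t$ statistics $(\nu,b)$, let $G_v$ and $G'_u$ be the products defining it for $f_v$ and $f'_u$. They are $[0,1]$-valued functions on $\Omega^n$ and $\Omega^{2n}$, where $\Omega=\mathrm{supp}\,\nu$. By (9),
$$\mathbb E\,|G_v(h)-G'_u(h\circ\pi_{uv})|=O_t(\kappa^{-1/2}).$$
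By Markov's inequality, the following holds on all but an $O_t(\kappa^{-1/2})$ fraction of the edges. For all these statistics, all $i$ and all $\omega$, the quantity
$$\mathbb E[G_v\mid h_i=\omega]-\mathbb EG_v$$
is within $1/(2t)$ of $\psi(\pi_{uv},\pi_{uv}^{-1}(i))$, computed for $G'_u$ and $\omega$.

Let $\mathcal L_u$ be the union of the lists that Lemma 5.3 gives for the functions $G'_u$, all $\omega$, and $\tau=1/(2t)$. Its size is at most some $K=K(t)$. Label $u$ by a random element of $\mathcal L_u$, or arbitrarily if the list is empty. If $f_v$ is not $t$-resilient, label $v$ by a coordinate that witnesses this.

Let $\beta$ be the probability that $f_v$ is not $t$-resilient. By richness and Lemma 5.3, this labeling has expected value at least
$$\frac{\beta-O_t(\kappa^{-1/2})-o(1)}{K}.$$
If the game has value at most $\delta$, then $\beta\le K\delta+O_t(\kappa^{-1/2})+o(1)\le\varepsilon/3$. ∎

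## 6 Proof of Theorems 1.4 and 1.5

### 6.1 The System of Linear Equations

For each constraint $C=P(v_1,\dots,v_{k'})$, start with $R_C=P^{-1}(1)$. Consider integer unknowns $z_v\in\mathbb Z^\Sigma$ and $\lambda_C\in\mathbb Z^{R_C}$, subject to
$$\sum_{r\in R_C}\lambda_C(r)=1,\qquad\sum_{r\in R_C}\lambda_C(r)\,\mathbf 1_{r_l}=z_{v_l}\quad\text{for all }l.\tag{10}$$

In each round, simultaneously delete $r$ from $R_C$ whenever (10) has no solution with $\lambda_C=\mathbf 1_r$. Repeat until nothing changes, and reject if some $R_C$ becomes empty. This takes polynomial time [KB79]. No tuple of a satisfying assignment is deleted, and each $R_C$ stays $\Gamma$-invariant.

Suppose we do not reject. Then all occurrences of a variable $v$ have the same projection $\Sigma_v$. Indeed, if $a$ lies in one projection, then some solution has $z_v=\mathbf 1_a$, and $z_v$ is supported on every other projection.

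Join two variables if they occupy linked positions of some $R_C$. Choose a representative $\bar v$ in each connected component. Composing the bijections along a path gives a bijection $\Sigma_{\bar v}\to\Sigma_v$, which we extend to a permutation $\sigma_v$ of $\Sigma$. Every solution of (10), over $\mathbb Z$ or $\mathbb Z_M$, satisfies $z_v=\sigma_vz_{\bar v}$.

Applying this to the solutions with $\lambda_C=\mathbf 1_r$ shows that two positions of $C$ are linked exactly when their variables lie in the same component. So $C$ determines distinct representatives $\bar v_1,\dots,\bar v_s$, a pattern $\Pi_C$ with $\sigma_l=\sigma_{v_l}$, and a relation $\bar R_C$ such that
$$R_C=\{(\sigma_la_{\iota(l)})_l:a\in\bar R_C\}.$$
The relation $\bar R_C$ is a reduct of $R_C$ with its symbols renamed. By tameness it is simple.

**Claim 6.1.** For every $M$, if we sample a uniform solution of (10) over $\mathbb Z_M$, then $(z_{\bar v_1},\dots,z_{\bar v_s})$ is uniform on $\mathrm{Aff}_M(\bar R_C)$.

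*Proof.* The solutions form a coset, so their image is uniform on a coset. By (10), this coset lies in $\mathrm{Aff}_M(\bar R_C)$. It contains $(\mathbf 1_{a_1},\dots,\mathbf 1_{a_s})$ for every $a\in\bar R_C$, so it is all of $\mathrm{Aff}_M(\bar R_C)$. ∎

### 6.2 The Rounding Procedure

Suppose that each representative $\bar v$ has a marginal $p_{\bar v}\in\mathfrak M$, and that each constraint has a view $T_C=(\Pi_C,\bar R_C,\mu_C)$ with these marginals. Suppose also that there is a centered Gaussian family $(\xi_{\bar v})$ whose covariance on every constraint is the one prescribed by $T_C$. Given a scheme $F$, round as follows.

1. Sample $n$ independent uniform solutions of (10) over $\mathbb Z_M$, and $n$ independent copies of the Gaussian family.
2. For each representative, independently sample $y_{\bar v}\in Y$ from $F_{p_{\bar v}}(z_{\bar v},\xi_{\bar v})$.
3. Assign $y_{\bar v}(\sigma_v)$ to each variable $v$.

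By Claim 6.1,
$$\Pr[C\text{ is satisfied}]=\mathrm{Round}(F,T_C).\tag{11}$$

### 6.3 Proof of Theorem 1.4

Let $\mathfrak M$ contain only the uniform distribution. Define
$$\alpha_{\mathcal P}=\sup_{\mathcal F}\ \min_{\text{views }T}\ \mathbb E_{F\sim\mathcal F}\,\mathrm{Round}(F,T),$$
where $\mathcal F$ ranges over finitely supported distributions on rounding schemes.

**Algorithm.** Fix $\mathcal F$ within $\varepsilon/2$ of the supremum, and run the procedure of Section 6.1. Since $\Gamma$ is transitive, $\Sigma_v=\Sigma$ for all $v$. Each $\sigma_v$ commutes with $\Gamma$, so $\bar R_C$ is $\Gamma$-invariant. The uniform distribution on $\bar R_C$ therefore has uniform marginals, and $\bar R_C$ gives a frame.

We seek distributions $\mu_C$ on $\bar R_C$ with uniform marginals, and a positive semidefinite matrix indexed by the representatives. The matrix must have identity diagonal blocks, and its blocks on each $C$ must equal the covariances prescribed by $\mu_C$. This is a semidefinite program. It is feasible on satisfiable instances: apply a uniformly random element of $\Gamma$ to a satisfying assignment, and take the resulting marginals and covariances.

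In polynomial time [GLS88] we can meet the equalities between off-diagonal blocks and covariances to any constant accuracy $\eta$, and the other conditions exactly. If this fails, we reject. Otherwise we round with $F\sim\mathcal F$.

The finitely many schemes in $\mathcal F$ are fixed, and their payoffs are uniformly continuous in the covariance. They can also be tabulated to any constant precision. For small enough $\eta$, (11) shows that the expected value is at least $\alpha_{\mathcal P}-\varepsilon$. This bound holds on every instance that we do not reject, which gives the deterministic decision algorithm as well.

**Test and hardness.** By (1) and Theorem 5.1, it suffices to show that for every $\alpha'>\alpha_{\mathcal P}$ some $\mathcal D$ has $\mathrm{sound}(\mathcal D)<\alpha'$. Suppose not.

By the minimax theorem, for every finite set of tests there is a probability measure on $W$ whose mean is at least $\alpha'$ on each of them. The probability measures on $W$ form a weakly compact set. So one measure $\lambda$ has this property for all tests.

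Fix $\eta>0$. The continuous functions on the space of views form a separable space. By Theorem 4.1, there are therefore countably many schemes $F_1,F_2,\dots$ such that the closed sets
$$\{w\in W:|w(T)-\mathrm{Round}(F_l,T)|\le2\eta\text{ for all tests }T\}$$
cover $W$. Finitely many of these sets cover all but $\eta$ of the mass of $\lambda$.

Sample $w\sim\lambda$, and choose the first of these finitely many schemes whose set contains $w$, or $F_1$ if there is none. The resulting $\mathcal F$ has payoff at least $\alpha'-3\eta$ on every test. By density and continuity, it has this payoff on every view. For small $\eta$ this contradicts the definition of $\alpha_{\mathcal P}$. ∎

### 6.4 Proof of Theorem 1.5

The basic SDP asks for distributions $\mu_C$ on $R_C$ and vectors $b_{v,a}$ such that
$$\langle b_{v_l,a},b_{v_{l'},a'}\rangle=\Pr_{r\sim\mu_C}[r_l=a,\ r_{l'}=a']$$
for all positions $l,l'$ of each constraint $C$, including $l=l'$.

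In each round of Section 6.1, also delete $r$ from $R_C$ if this SDP has no solution with $\mu_C(r)=1$. Accept if no $R_C$ becomes empty. Satisfiable instances are accepted, and all conclusions of Section 6.1 still hold. Let $\beta_{\mathcal P}$ be the infimum of the values of accepted instances. This proves the first item.

For the second item, fix an accepted instance $I$ with $\mathrm{val}(I)<\beta$. Average the Gram matrices and distributions of the SDP solutions that certify the surviving tuples. This gives a solution with $\mathrm{supp}\,\mu_C=R_C$ for every $C$. Such solutions form a nonempty semialgebraic set defined over $\mathbb Q$, so one of them is algebraic.

Put $p_v(a)=\|b_{v,a}\|^2$, and let $\mathfrak M$ be the set of marginals of the representatives. Transferring $\mu_C$ to $\bar R_C$ gives a test $T_C$. The SDP equalities force $b_{v,\sigma_va}=b_{\bar v,a}$. So for a standard Gaussian vector $\gamma$, the family
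$$\xi_{\bar v}=\sum_{a\in\Sigma_{\bar v}}\varphi_{p_{\bar v}}(a)\,\langle b_{\bar v,a},\gamma\rangle$$
has the covariances required in Section 6.2.

Let $\mathcal D$ be the distribution of $T_C$ for a random constraint of $I$. By (11), every scheme $F$ satisfies
$$\mathbb E_{T\sim\mathcal D}\,\mathrm{Round}(F,T)\le\mathrm{val}(I).$$
Theorem 4.1 then gives $\mathrm{sound}(\mathcal D)\le\mathrm{val}(I)<\beta$, and Theorem 5.1 applies. ∎

## A Omitted Proofs

We verify the examples of Section 1.3. Suppose a relation has arity at most $3$, and any two of its positions are connected or linked. Then its reduct is pairwise connected, and so it is simple. We use this in examples 1, 2 and 4.

**1. Mildly symmetric collections.** Let $a$ be a satisfying triple. Each two-coordinate projection of $\{\tau_ia\}$ is a connected graph on $\Sigma\sqcup\Sigma$. Otherwise a component $(X,X')$ would give the integer embedding $\mathbf 1_X(x_j)-\mathbf 1_{X'}(x_{j'})=0$. We use only this connectivity.

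In the monoid generated by the $\tau_i$, choose an idempotent $e$ whose image $\Sigma'$ is as small as possible. By minimality, $e\tau$ permutes $\Sigma'$ for every $\tau$ in the monoid. These permutations form a group $\Gamma$ that preserves the predicates. Applying $e$ to an assignment never lowers its value, so restricting the alphabet to $\Sigma'$ preserves the value of every instance.

For a satisfying triple $a$ over $\Sigma'$, the orbit $\Gamma a$ contains the image of $\{\tau_ia\}$ under $e$. So the orbit is pairwise connected on all of $\Sigma'$. Hence $\Gamma$ is transitive, and every nonempty invariant set of satisfying triples is pairwise connected.

**2. Primitive groups.** Consider a two-coordinate projection of a nonempty invariant relation. Its connected components induce a $\Gamma$-invariant partition on each side. By primitivity, either there is one component or all parts are singletons. In the second case the positions are linked.

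**3. Strong coloring.** The only nonempty invariant relation consists of all tuples of distinct symbols. Given $j$, split the other positions into two nonempty sets. Each has size at most $k-2\le|\Sigma|-2$. So for any two symbols, some assignment of distinct symbols to that set avoids both. Thus $j$ is connected to each of the two sets.

**4. Boolean predicates.** Consider a bipartite graph with at most two vertices on each side and no isolated vertex. If it is disconnected, it is a perfect matching. ∎
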